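\documentclass[reqno]{amsart}
\usepackage{enumerate,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{result}[thm]{Result}
\numberwithin{equation}{section}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\ip}[1]{\langle#1\rangle}
\newcommand{\rl}{\mathbb{R}}
\newcommand{\cx}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Hp}{\mathbb{H}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Nn}{\mathcal{N}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\gl}{\mathfrak{g}}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Proper maps of domains with many automorphisms]{Proper holomorphic maps between homogeneous domains and between domains with compact quotients}
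\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine all proper holomorphic maps between two bounded domains of the same dimension, each of which is either homogeneous or the universal cover of a compact manifold. Up to biholomorphisms, such a map is a product of finite Blaschke products and an identity map. In particular it is biholomorphic unless the source has a disc factor. The main step is a similar statement for proper correspondences between arbitrary Siegel domains, which we obtain by using the Bergman kernel to extend the correspondence across the skeleton.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Proper maps of domains with many automorphisms}
Let $\D$ be the unit disc and $\Hp$ the upper half-plane. A bounded domain $D\subset\cx^n$ is \emph{homogeneous} if $\Aut(D)$ acts transitively on it. It \emph{covers a compact manifold} if a discrete subgroup of $\Aut(D)$ acts freely on it with compact quotient. It \emph{has a disc factor} if it is biholomorphic to the product of $\D$ with a complex manifold, possibly a point. Alexander \cite{Al} proved that a proper holomorphic self-map of the ball in $\cx^n$, $n\geq2$, is an automorphism, and his theorem has been extended to all bounded symmetric domains without disc factors. These domains are homogeneous and cover compact manifolds. We show that for a simply connected domain either of the two properties is enough.

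\begin{thm}\label{thm-main}
Let $D,D'\subset\cx^n$ be bounded domains. Suppose that each of them is homogeneous, or is simply connected and covers a compact manifold. Let $f:D\to D'$ be a proper holomorphic map. Then:
\begin{enumerate}[(i)]
\item $D$ and $D'$ are biholomorphic;
\item there are an integer $m\geq0$, a complex manifold $D_0$, biholomorphisms $\Phi$ and $\Phi'$ from $\D^m\times D_0$ onto $D$ and $D'$, and finite Blaschke products $B_j$, such that
\[ (\Phi')^{-1}\circ f\circ\Phi=B_1\times\dots\times B_m\times\id_{D_0}.\]
\end{enumerate}
In particular, if $D$ has no disc factor, then $f$ is biholomorphic.
\end{thm}

\noindent\emph{Remark:} Nothing is assumed about the boundaries. The theorem applies, for example, to the Bers domains that cover Kodaira fibrations.

\medskip

Every bounded homogeneous domain is biholomorphic to a Siegel domain \cite{VGP}. We recall these domains in Section~\ref{sec-siegel}; they include the tubes over all open convex cones whose closures contain no line. Each Siegel domain is linearly equivalent to a product $\Hp^m\times D_0$, where $D_0$ is a Siegel domain from which no further half-plane can be split off linearly. By a \emph{proper correspondence} between domains $D,D'\subset\cx^n$ we mean an irreducible closed analytic subset of $D\times D'$, of dimension $n$, whose projections to $D$ and $D'$ are proper. The next theorem does not assume homogeneity.

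\begin{thm}\label{thm-siegel}
Let $\Gamma$ be a proper correspondence between Siegel domains $D=\Hp^m\times D_0$ and $D'$ in $\cx^n$. Then $D'$ is linearly equivalent to $D$. After $D'$ is identified with $D$ by a suitable biholomorphism,
\[ \Gamma=\Gamma_1\times\dots\times\Gamma_m\times\{(p,p):p\in D_0\},\]
where each $\Gamma_j\subset\Hp\times\Hp$ is a proper correspondence.
\end{thm}

\begin{cor}\label{cor-factor}
Let $D$ be a Siegel domain or a bounded homogeneous domain, with no disc factor. Let $f$ be a proper holomorphic map from $D$ to a complex manifold of the same dimension. Then the fibres of $f$ are the orbits of a finite subgroup of $\Aut(D)$.
\end{cor}

\subsection{From extension to rigidity}
The proper self-maps of the polydisc are described by the work of Remmert and Stein \cite{RS}. Alexander's theorem was extended to classical domains by Tumanov and Khenkin \cite{TK1}, and to irreducible symmetric domains by Henkin and Novikov \cite{HN}. Maps between two symmetric domains were treated by Tu \cite{Tu}, Bharali and Janardhanan \cite{BJ}, and Seo \cite{Se}. Corollary~\ref{cor-factor} is due to Rudin \cite{Ru} for the ball; for symmetric domains see Meschiari \cite{Me} and Mok, Ng and Tu \cite{MNT}.

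Outside the symmetric case, the closest result is that of Tumanov and Khenkin \cite{TK2} on nondegenerate Siegel domains. It rests on the CR geometry of the skeleton, and requires the values of the Hermitian form to span the whole space in which the cone lies. This excludes all tube domains. It also excludes Piatetski-Shapiro's nonsymmetric homogeneous domain in $\cx^4$, where these values lie on one ray of a three-dimensional cone. To our knowledge, Alexander's theorem has remained open for general homogeneous domains, for general Siegel domains, and for general domains covering compact manifolds.

Our plan is taken from Chakrabarti and Verma \cite{CV}. They observed that Bell's method of extending proper maps works on product domains, in spite of the corners, because the form of the Bergman kernel supplies the regularity that is needed. Once the map is known at the boundary, the analytic discs lying there force it to split, by an argument of Ligocka \cite{Li}. We apply this idea to Siegel domains, whose boundaries can be as singular as an arbitrary convex cone. The product formula for the kernel is replaced by formula \eqref{eq-kernel} below. It shows that the kernel continues past the boundary, as it does for the circular domains studied by Bell \cite{Be1,Be2}. This gives a holomorphic extension at one point of the skeleton, and the discs in the boundary then separate the half-plane factors from the rest.

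The remaining factor needs a further argument. We prove that on it every local equivalence at a point of the skeleton is global (Theorem~\ref{thm-local}). The grading of vector fields used for this goes back to Kaup, Matsushima and Ochiai \cite{KMO}. The use of the Euler field to control local maps is also known; see \cite{IK}.

\subsection{General remarks}
Some hypothesis on the target is needed in Theorem~\ref{thm-main}, as the map $(z,w)\mapsto(z,w^2)$ on the ball shows. Conclusion (i) holds whenever both automorphism groups act cocompactly (Proposition~\ref{prop-rescale}). We do not prove (ii) in that generality.

Section~\ref{sec-siegel} collects facts about Siegel domains. The extension is proved in Section~\ref{sec-extension} and the local theorem in Section~\ref{sec-local}. Section~\ref{sec-proof2} contains the proofs of Theorem~\ref{thm-siegel} and Corollary~\ref{cor-factor}, and Section~\ref{sec-proof1} that of Theorem~\ref{thm-main}.

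\section{Siegel domains}\label{sec-siegel}

\subsection{Geometry}
Let $V$ be a real vector space and $C\subset V$ a nonempty open convex cone whose closure contains no line. Put $C^*=\{\xi\in V^*:\xi\geq0\text{ on }C\}$. We extend functionals on $V$ complex linearly to $V_\cx$. Let $U$ be a complex vector space, possibly zero. Let $F:U\times U\to V_\cx$ be a Hermitian map, linear in the first variable, with $F(w,w)\in\ol C\setminus\{0\}$ for $w\neq0$. For $p=(z,w)\in V_\cx\times U=\cx^n$ put
\[ y(p)=\Im z-F(w,w).\]
The associated \emph{Siegel domain} is the convex domain $D=y^{-1}(C)$, and its \emph{skeleton} is $\Sigma=y^{-1}(0)$. A point counts as a Siegel domain. The data of a second Siegel domain will carry primes.

The group $\Aut(D)$ contains the dilations $\delta_t(z,w)=(t^2z,tw)$, $t>0$, the rotations $(z,w)\mapsto(z,e^{i\theta}w)$, and the group $\Nn$ of the maps
\[ (z,w)\mapsto\bigl(z+a+2iF(w,c)+iF(c,c),\,w+c\bigr),\qquad a\in V,\ c\in U.\]
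The orbits of $\Nn$ are the level sets of $y$. We say that $D$ \emph{splits off a half-plane} if, in suitable linear coordinates, $V=\rl\times V_1$, $C=(0,\infty)\times C_1$, and $F$ takes its values in $(V_1)_\cx$. In that case $D=\Hp\times D_1$ for a Siegel domain $D_1$. Repeating this gives the decomposition $D=\Hp^m\times D_0$ of the introduction.

Choose a basis $\xi_1,\dots,\xi_k$ of $V^*$ in the interior of $C^*$, and put
\begin{equation}\label{eq-theta}
\beta_a=(\xi_a(z)+i)^{-1},\qquad \Theta=(\beta_1,\dots,\beta_k,\beta_1w).
\end{equation}
On $D$ we have $\Im\xi_a(z)\geq c\abs{w}^2$ for some $c>0$. Hence $\Theta$ maps $D$ biholomorphically onto a bounded domain. If $\Theta(p_\nu)$ converges to a point whose first $k$ coordinates are nonzero, then $p_\nu$ converges in $\cx^n$.

\begin{lem}\label{lem-discs}
A point $p\in\ol D$ belongs to $\Sigma$ if and only if every holomorphic disc in $\ol D$ centred at $p$ is constant.
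\end{lem}
\begin{proof}
If $y(p)\neq0$, then $\lambda\mapsto p+(\lambda y(p),0)$, $\abs\lambda<1$, is a nonconstant disc in $\ol D$. Conversely, consider a disc in $\ol D$ centred at a point of $\Sigma$. Along it, $\xi_1(y)=\Im\xi_1(z)-\xi_1(F(w,w))$ is nonnegative and superharmonic, and it vanishes at the centre. So it vanishes identically, and $y\equiv0$. Then $\xi_1(F(w,w))$ is harmonic, so $w$ is constant. Finally $\Im z$, and hence $z$, is constant.
\end{proof}

\subsection{The Bergman kernel}
Let $A^2(D)$ be the Bergman space and $K$ its reproducing kernel. The function $\kappa(\zeta)=K((i\zeta,0),(i\ol\zeta,0))$ is holomorphic on $C+iV$. For $p=(z,w)$ and $q=(\tilde z,\tilde w)$ in $D$ we have
\begin{equation}\label{eq-kernel}
K(p,q)=\kappa\Bigl(\frac{z-\ol{\tilde z}}{2i}-F(w,\tilde w)\Bigr).
\end{equation}
Indeed, the real part of the argument is $\frac12\bigl(y(p)+y(q)+F(w-\tilde w,w-\tilde w)\bigr)\in C$. Both sides are holomorphic in $p$ and antiholomorphic in $q$, and they agree on the diagonal by $\Nn$-invariance.

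\begin{lem}\label{lem-kernel}
(1) For $q\in D$, the function $K(\cdot,q)$ extends holomorphically to a neighbourhood of $\ol D$ in $\cx^n$.

(2) Let $p_1,\dots,p_r\in\ol D$ be distinct. Then $K(p_i,q)$ and the first derivatives of $K(\cdot,q)$ at the $p_i$ are $r(n+1)$ linearly independent functions of $q\in D$.
\end{lem}
\begin{proof}
The right side of \eqref{eq-kernel} is defined whenever $y(p)+y(q)\in C$. This gives (1). For (2), fix $e\in C$ and put $v=(ie,0)$. By \eqref{eq-kernel}, $K(p,q+v)=K(p+v,q)$. A linear relation at the points $p_i$ therefore gives the same relation at the interior points $p_i+v$. It is then satisfied by the $1$-jets of all functions in $A^2(D)$. But $A^2(D)$ contains $(P\circ\Theta)\det d\Theta$ for every polynomial $P$, so these jets are arbitrary.
\end{proof}

The Bergman metric of a Siegel domain is complete, since it dominates the Carath\'eodory metric and Carath\'eodory balls are relatively compact; see \cite{Ko}. For a holomorphic vector field $X$ on $D$, put
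\[ \sigma_X=2\Re\bigl(X\log K(p,p)+\operatorname{div}X\bigr).\]
This is the divergence of the real flow of $X$ with respect to the invariant volume form $K(p,p)\,dV$. It is real linear in $X$, and $\sigma_{\gamma_*X}=\sigma_X\circ\gamma^{-1}$ for $\gamma\in\Aut(D)$. Moreover,
\begin{equation}\label{eq-complete}
X\text{ is complete on }D\iff\sigma_X\equiv0.
\end{equation}
To see the nontrivial direction, note that a local flow preserving this volume form preserves the Bergman metric, and that a Killing field of a complete metric is complete. By a theorem of H.~Cartan, the complete holomorphic fields form a real vector space of finite dimension.

\section{Extension across the skeleton}\label{sec-extension}

A \emph{local equivalence} of $D$ and $D'$ at $b$ is a biholomorphism $f:W\to W'$ between open subsets of $\cx^n$, with $b\in W$ and $f(W\cap D)=W'\cap D'$. We use the following uniqueness theorem.

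\begin{result}[Luzin--Privalov; see \cite{CL}]\label{res-LP}
A meromorphic function on $\Hp$ with nontangential limit zero on a subset of $\rl$ of positive measure vanishes identically.
\end{result}

\begin{prop}\label{prop-extend}
Let $\Gamma$ be a proper correspondence between Siegel domains $D$ and $D'$. Then there is a local equivalence $f:W\to W'$ of $D$ and $D'$ at some point $b\in\Sigma$, whose graph over $W\cap D$ lies in $\Gamma$.
\end{prop}

\begin{proof}
The projections of $\Gamma$ are finite branched coverings, of degrees $r$ and $r'$ say. Outside a proper analytic subset $Z\subset D$, the set $\Gamma$ is locally the union of the disjoint graphs of holomorphic maps $f_1,\dots,f_r$, with nonzero Jacobians $J_i$. Outside a proper analytic subset $Z'\subset D'$ there are inverse branches $g_1,\dots,g_{r'}$, with Jacobians $J_j'$.

\emph{Step 1: the transformation formula.} We recall Bell's argument \cite{Be2}. Put
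\[ \mathcal T\phi=\sum_iJ_i\cdot(\phi\circ f_i),\qquad \mathcal T'\psi=\sum_jJ_j'\cdot(\psi\circ g_j).\]
By change of variables and the $L^2$ removable singularity theorem, these are bounded operators $A^2(D')\to A^2(D)$ and $A^2(D)\to A^2(D')$. They are adjoint, because $\ip{\mathcal T\phi,\psi}$ and $\ip{\phi,\mathcal T'\psi}$ are the same integral over $\Gamma$. Applying this to the kernels gives, for $q\in D'\setminus Z'$,
\begin{equation}\label{eq-bell}
h_q(p):=\sum_iJ_i(p)K'(f_i(p),q)=\sum_jK(p,g_j(q))\ol{J_j'(q)}.
\end{equation}
By Lemma~\ref{lem-kernel}(1), each $h_q$ extends holomorphically to a neighbourhood of $\ol D$. The first expression for $h_q(p)$ is valid at every $p$ whose fibre consists of $r$ distinct points, since the $f_i$ are holomorphic near such a point.

\emph{Step 2: limits of the branches.} Write a point of $D\setminus Z$ as $b_0+(ie,0)$, with $b_0\in\Sigma$ and $e\in C$. Put $\ell(\lambda)=b_0+(\lambda e,0)$. Then $\ell(\Hp)\subset D$ and $\ell(\rl)\subset\Sigma$. Let $\Theta'$ be the map \eqref{eq-theta} for $D'$. The symmetric polynomials in the $r$ vectors $\Theta'(f_i(\ell(\lambda)))$ extend to bounded holomorphic functions of $\lambda\in\Hp$. By Fatou's theorem, the unordered $r$-tuple of these vectors has a nontangential limit at almost every $s\in\rl$.

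Choose a linear functional $\Lambda$ that separates the $r$ vectors at $\lambda=i$. The bounded holomorphic function
\[ \prod_{i\neq j}\bigl(\Lambda\Theta'(f_i)-\Lambda\Theta'(f_j)\bigr)\cdot\prod_{i,a}\beta_a'(f_i),\]
restricted to $\ell(\Hp)$, is not identically zero. So it has nonzero limits almost everywhere. Hence, for almost every $s$, the points $f_i(\ell(\lambda))$ converge nontangentially to $r$ distinct points $p_1,\dots,p_r$ of $\ol{D'}\subset\cx^n$. We label the branches near $s$ accordingly.

\emph{Step 3: limits of the Jacobians.} Fix such an $s$, and put $M=r(n+1)$. By Lemma~\ref{lem-kernel}(2), there are $q_1,\dots,q_M\in D'\setminus Z'$ at which the $M$ functions of that lemma form an invertible matrix. For $a\in\cx^r$, and for $x=(x_1,\dots,x_r)$ near $(p_1,\dots,p_r)$, define
\[ \Psi(a,x)=\Bigl(\sum_ia_iK'(x_i,q_\nu)\Bigr)_{1\leq\nu\leq M},\qquad h=(h_{q_\nu})_{1\leq\nu\leq M}.\]
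By \eqref{eq-bell}, $\Psi((J_i),(f_i))=h$. The map $\Psi$ is linear in $a$, and is injective in $a$ when $x=(p_i)$. Since $h$ is continuous at $\ell(s)$, the $J_i\circ\ell$ have finite nontangential limits $a_i^0$ at $s$.

The Jacobians $J_i$ are the branches of a meromorphic function on $\Gamma$. Their product is therefore meromorphic on $D$, and it is holomorphic and nonzero near $\ell(i)$. By Result~\ref{res-LP}, we can choose $s$ so that all $a_i^0$ are nonzero. Put $b=\ell(s)$.

\emph{Step 4: the extension.} With this choice, $d\Psi$ is invertible at $((a_i^0),(p_i))$. Let $\Psi^{-1}$ be the local inverse. Then $\Psi^{-1}\circ h$ is holomorphic on a ball $W$ about $b$. It coincides with $((J_i),(f_i))$ near $\ell(s+i\epsilon)$ for small $\epsilon>0$. Thus $f_1$ continues to a holomorphic map $f$ on $W$, whose Jacobian at $b$ is $a_1^0\neq0$. Shrink $W$ so that $f$ is injective.

The set $\Gamma$ is a closed analytic subset of $D\times\cx^n$, and $W\cap D$ is connected. So the graph of $f$ over $W\cap D$ lies in $\Gamma$. As the projection $\Gamma\to D'$ is proper, no point of $W\cap\partial D$ is mapped into $D'$. Now take a ball $W'\subset f(W)$ about $f(b)$, and replace $W$ by $f^{-1}(W')$. Then $f(W\cap D)$ is nonempty, open and closed in the convex set $W'\cap D'$, so the two are equal.
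\end{proof}

\section{Local equivalences at the skeleton}\label{sec-local}

\begin{thm}\label{thm-local}
Let $f$ be a local equivalence of Siegel domains $D=\Hp^m\times D_0$ and $D'$ at a point $b\in\Sigma$. Then $D'$ is linearly equivalent to $D$. Moreover, there are a biholomorphism $\Phi:D\to D'$ and biholomorphic germs $\psi_j$ of one variable such that, on $D$ near $b$,
\[ f=\Phi\circ(\psi_1\times\dots\times\psi_m\times\id_{D_0}).\]
\end{thm}

\subsection{Tangent vector fields}
Call a holomorphic vector field $X=(X^z,X^w)$ \emph{tangent} if, at each point $p=(z,w)\in\ol D$ where it is defined,
\begin{equation}\label{eq-tangent}
\xi\bigl(\Im X^z-2\Re F(X^w,w)\bigr)=0\quad\text{for all }\xi\in C^*\text{ with }\xi(y(p))=0.
\end{equation}
In the real coordinates $(\Re z,w,y)$, the set $\ol D$ is $V\times U\times\ol C$. Condition \eqref{eq-tangent} says that $X$ and $-X$ lie in its tangent cones. By Nagumo's theorem \cite{Nag}, this holds exactly when the local real flow of $X$ preserves $\ol D$ in both time directions. In particular, local equivalences carry tangent fields to tangent fields.

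Let $\gl(C)$ be the Lie algebra of the linear automorphism group of $C$. By the same theorem, a linear map $A$ lies in $\gl(C)$ if and only if $\xi(Av)=0$ for all $v\in\ol C$ and $\xi\in C^*$ with $\xi(v)=0$.

Let $\hh(D)$ be the real vector space of germs of tangent fields at $0$. A field $X$ has \emph{weight} $d$ if $\delta_t^*X=t^dX$. Every germ is a convergent sum of polynomial fields $X_d$ of weights $d\geq-2$. Apply \eqref{eq-tangent} at $\delta_tp$ and expand in $t$. This shows that if $X\in\hh(D)$, then each $X_d$ is tangent on all of $\cx^n$.

The following lemma is an infinitesimal form of the splitting argument in \cite{Li,CV}.

\begin{lem}\label{lem-split}
If $D=\Hp\times D_1$, then every $X\in\hh(D)$ has the form $a(\zeta)\partial_\zeta+X_1$. Here $\zeta$ is the coordinate on $\Hp$, the germ $a$ is real on $\rl$, and $X_1\in\hh(D_1)$.
\end{lem}
\begin{proof}
Write $X=a(\zeta,p)\partial_\zeta+X_1(\zeta,p)$. For real $\zeta$, condition \eqref{eq-tangent} makes the holomorphic function $a(\zeta,\cdot)$ real on $D_1$ near $0$, hence constant. So $a$ depends only on $\zeta$.

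For $\zeta\in\Hp$ near $0$, the field $X_1(\zeta,\cdot)$ is tangent for $D_1$. Differentiating in $\zeta$, we see that every complex multiple of $\partial X_1/\partial\zeta$ is tangent. The complex integral curves of this field through points of the skeleton of $D_1$ therefore lie in $\ol{D_1}$. They are constant by Lemma~\ref{lem-discs}. So the field vanishes on the skeleton, which is a generic real submanifold, and hence it vanishes identically.
\end{proof}

\begin{prop}\label{prop-fields}
If $D$ does not split off a half-plane, then every tangent field of pure weight is complete on $D$. Consequently only finitely many weights occur in $\hh(D)$.
\end{prop}

\noindent We first deduce the local theorem from this proposition.

\begin{proof}[Proof of Theorem~\ref{thm-local}]
By Lemma~\ref{lem-discs}, $f$ maps $\Sigma$ onto $\Sigma'$ near $b$. Elements of $\Nn$ respect the decomposition $D=\Hp^m\times D_0$. Composing with elements of $\Nn$ and $\Nn'$, we may therefore assume that $b=0$ and $f(0)=0$.

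The complex tangent space of $\Sigma$ at $0$ is $U$, so $df(0)$ maps $U$ onto $U'$. Hence, as $t\to0$, the maps $f_t=\delta_t^{-1}f\delta_t$ converge locally uniformly to
\[ f_0(z,w)=(Az+Q(w),Bw),\]
where $A$ and $B$ are linear isomorphisms and $Q$ is quadratic. The same applies to $f^{-1}$, so $f_0(\ol D)=\ol{D'}$ and $f_0(\Sigma)=\Sigma'$. The last equality says that
\[ \Im\bigl(A(x+iF(w,w))+Q(w)\bigr)=F'(Bw,Bw)\qquad(x\in V,\ w\in U).\]
Taking $w=0$ shows that $A$ is real. Replacing $w$ by $iw$ then gives $Q=0$. So $f_0$ is a linear equivalence of $D$ with $D'$. From now on we assume that $D'=D$ and $f_0=\id$.

Let $E=2z\partial_z+w\partial_w$ be the generator of the dilations, and $E_0$ the corresponding field on $D_0$. Then $f_*E\in\hh(D)$. Since $f_t\to\id$, all terms of $f_*E-E$ have positive weight. By Lemma~\ref{lem-split},
\[ f_*E=\sum_{j=1}^ma_j(\zeta_j)\partial_{\zeta_j}+Y,\qquad a_j(\zeta)=2\zeta+O(\zeta^2),\quad Y\in\hh(D_0).\]
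Each $a_j\partial_\zeta$ is carried to $2\zeta\partial_\zeta$ by a holomorphic germ $\chi_j(\zeta)=\zeta+O(\zeta^2)$.

Suppose that $Y\neq E_0$, and let $X$ be the term of lowest weight $d\geq1$ in $Y-E_0$. By Proposition~\ref{prop-fields}, the flow $\phi_s$ of $X$ consists of automorphisms of $D_0$. Since $X(0)=0$, each $\phi_s$ is also a local equivalence fixing $0$. As $[E_0,X]=d\cdot X$, there is a real $s$ for which all terms of $(\phi_s)_*Y-E_0$ have weight greater than $d$. Only finitely many weights occur in $\hh(D_0)$. So after finitely many steps we obtain $g\in\Aut(D_0)$, holomorphic near $0$, with $g_*Y=E_0$. Since $g$ is a composition of flows of fields of positive weight, $\delta_t^{-1}g\delta_t\to\id$.

The germ $h=(\chi_1\times\dots\times\chi_m\times g)\circ f$ preserves $E$, so it commutes with the dilations. Thus $h=\lim_{t\to0}\delta_t^{-1}h\delta_t=\id$. This gives the required form of $f$.
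\end{proof}

\subsection{Two lemmas on cones}
The tube $\Omega_C=V+iC$ is the Siegel domain with $U=0$. On the diagonal its Bergman kernel is $e^{\varphi(\Im z)}$, where $\varphi$ is a smooth function on $C$ with positive definite Hessian. The transformation law of the kernel under linear automorphisms gives
\begin{equation}\label{eq-phi}
d\varphi_v(Av)=-2\tr A\qquad(v\in C,\ A\in\gl(C)).
\end{equation}

\begin{lem}\label{lem-quadratic}
Let $P:V\to V$ be a polynomial map of degree at most two, with $dP(x)\in\gl(C)$ for all $x\in V$. Then $P(z)\partial_z$ is complete on $\Omega_C$.
\end{lem}
\begin{proof}
For $z=x+iv$ we have $\Im P(z)=dP(x)v$ and $\Re\tr dP(z)=\tr dP(x)$. By \eqref{eq-phi},
\[ \sigma_{P\partial_z}=d\varphi_v(dP(x)v)+2\tr dP(x)=0.\]
Now apply \eqref{eq-complete}.
\end{proof}

The algebra used in the next proof, and formula \eqref{eq-S}, are familiar from the theory of automorphisms of tube domains; see \cite{Ro}.

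\begin{lem}\label{lem-cubic}
Let $T:V^3\to V$ be a nonzero symmetric trilinear map, with $T(a,b,\cdot)\in\gl(C)$ for all $a,b$. Then
\[ T(v,v,v)=\sum_{j=1}^lt_j\,\eta_j(v)^3e_j,\]
where $l\geq1$, the real numbers $t_j$ are nonzero, the $e_j\in V$ are linearly independent, and each map $v\mapsto\eta_j(v)e_j$ is a projection of rank one belonging to $\gl(C)$.
\end{lem}
\begin{proof}
Fix $e\in C$, and give $V$ the inner product $\ip{\cdot,\cdot}=d^2\varphi_e$. Define a commutative product on $V$ by $\ip{ab,c}=-\frac12d^3\varphi_e(a,b,c)$. Multiplication by any element is a symmetric operator. Differentiating \eqref{eq-phi} twice gives
\begin{equation}\label{eq-A}
\ip{Aa,b}+\ip{a,Ab}=2\ip{(Ae)a,b}\qquad(A\in\gl(C)).
\end{equation}
The case $A=\id$ shows that $e$ is a unit for the product.

Let $S:V^2\to V$ be symmetric and bilinear, with $S(a,\cdot)\in\gl(C)$ for all $a$. Write \eqref{eq-A} for $S(a,\cdot)$ on the pair $(b,c)$, for $S(b,\cdot)$ on $(a,c)$, and for $S(c,\cdot)$ on $(a,b)$. Adding the first two and subtracting the third gives
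\[ \ip{S(a,b),c}=\ip{S(a,e)b,c}+\ip{S(b,e)a,c}-\ip{S(c,e)a,b}.\]
Taking $b=e$ shows that $S(c,e)=sc$, where $s=S(e,e)$. Hence
\begin{equation}\label{eq-S}
S(a,b)=(sa)b+(sb)a-s(ab).
\end{equation}

Put $R=T(e,e,\cdot)$, and apply this to $S=T(c,\cdot,\cdot)$, for which $s=Rc$. We get $T(c,a,e)=(Rc)a$, and so $(Rc)a=(Ra)c$. Taking $a=e$ shows that $R$ is multiplication by $Re$. In particular $R$ is symmetric, and
\[ \ip{R(ab),c}=\ip{b,a(Rc)}=\ip{b,(Ra)c}=\ip{(Ra)b,c}.\]
Thus $R(ab)=(Ra)b$. It follows that $I=R(V)$ is an ideal, and \eqref{eq-S} becomes
\begin{equation}\label{eq-T}
T(a,b,c)=R\bigl((ca)b+(cb)a-c(ab)\bigr).
\end{equation}
In particular $I\neq0$. Symmetry of $T$ in $b$ and $c$ gives $R((ac)b-(ab)c)=0$. Since $R$ is injective on $I$, all multiplication operators commute on $I$.

So $I$ has an orthogonal basis $e_1,\dots,e_l$ with $be_j=\eta_j(b)e_j$ for all $b\in V$, where $\eta_j\in V^*$ and $\eta_j(e)=1$. From $\ip{b,e_j^2}=\eta_j(b)\abs{e_j}^2$ we see that $e_j^2\neq0$. After rescaling we may assume that $e_j^2=e_j$. Then $\eta_j(b)=\ip{b,e_j}/\abs{e_j}^2$, and $\eta_j(ab)=\eta_j(a)\eta_j(b)$.

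Multiplication by $Rc$ is the map $T(c,e,\cdot)$, which lies in $\gl(C)$. Hence multiplication by $e_j$, which is the projection $v\mapsto\eta_j(v)e_j$, lies in $\gl(C)$. Finally $Rv=\sum_jt_j\eta_j(v)e_j$ with $t_j=\eta_j(Re)\neq0$. The formula now follows from \eqref{eq-T}.
\end{proof}

\subsection{Completeness of tangent fields}

\begin{proof}[Proof of Proposition~\ref{prop-fields}]
\emph{Step 1: rotation-invariant fields.} A polynomial field invariant under the rotations has the form
\[ X=P(z)\partial_z+(M(z)w)\partial_w,\]
with $M(z)\in\operatorname{End}(U)$. Suppose that $X$ is tangent. Condition \eqref{eq-tangent} at the points $(x,0)$, $x\in V$, shows that $P$ is real on $V$. Next use \eqref{eq-tangent} at $(x+itv,0)$, with $v\in\ol C$ and $t>0$, and take the term of first order in $t$. This shows that $dP(x)\in\gl(C)$.

Fix $w\in U$ and put $v=F(w,w)$. Condition \eqref{eq-tangent} at the point $(x+itv,\sqrt t\,w)\in\Sigma$ reads
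\[ \Im P(x+itv)=2t\Re F(M(x+itv)w,w).\]
Comparing the coefficients of $t$ and of $t^3$ gives
\begin{align*}
dP(x)v&=2\Re F(M(x)w,w),\\
\tfrac16d^3P(x)(v,v,v)&=\Re F(d^2M(x)(v,v)w,w).
\end{align*}
Differentiate the first identity twice in $x$, in the direction $v$. The result is the second identity with $\frac12$ in place of $\frac16$. Therefore $d^3P(x)(v,v,v)=0$.

Suppose that $T=d^3P(x)$ is nonzero for some $x\in V$. Lemma~\ref{lem-cubic} applies to $T$. It gives a projection $\Pi\in\gl(C)$ of rank one with $\Pi F(w,w)=0$ for all $w$. The maps $e^{s\Pi}=e^s\Pi+(1-\Pi)$ preserve $\ol C$. Letting $s\to\pm\infty$, we see that $\Pi$ and $1-\Pi$ map $\ol C$ into itself. Thus $\ol C$ is the product of the ray $\Pi\ol C$ and the cone $(1-\Pi)\ol C$. So $D$ splits off a half-plane, contrary to the hypothesis.

Hence $P$ has degree at most two, and $P\partial_z$ is complete on $\Omega_C$ by Lemma~\ref{lem-quadratic}. The differential equation for $w$ is linear, so $X$ is complete on $\Omega_C\times U$. This set contains $D$. The flow of $X$ preserves $\ol D$ because $X$ is tangent, and so it preserves $D$. Thus $X$ is complete on $D$.

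\emph{Step 2: induction on the weight.} Let $X$ be tangent of weight $d$, and assume the result for smaller weights. This assumption is empty when $d=-2$. Let $\gamma\in\Nn$. Since $\delta_t^{-1}\gamma\delta_t\to\id$ as $t\to\infty$, the tangent polynomial field $\gamma_*X-X$ has only terms of weight less than $d$. By \eqref{eq-complete} and the inductive assumption,
\[ \sigma_X\circ\gamma^{-1}=\sigma_X.\]
So $\sigma_X$ is a function of $y$ alone, and is therefore invariant under the rotations. Let $X^\natural$ be the average of $X$ over the rotations. Then $\sigma_X=\sigma_{X^\natural}$. The field $X^\natural$ is tangent and rotation-invariant, so $\sigma_{X^\natural}=0$ by Step 1. Hence $X$ is complete.

The last assertion holds because the space of complete fields has finite dimension.
\end{proof}

\section{Proof of Theorem~\ref{thm-siegel}}\label{sec-proof2}

Apply Theorem~\ref{thm-local} to the local equivalence given by Proposition~\ref{prop-extend}, and identify $D'$ with $D$ by $\Phi$. Then $\Gamma$ contains the graph of $\psi_1\times\dots\times\psi_m\times\id_{D_0}$ over a nonempty open subset of $D$. Choose a point of this graph.

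For each $j$, fix all coordinates of the chosen point except the $j$th half-plane coordinates in the source and in the target. The resulting slice of $\Gamma$ is a closed analytic subset of $\Hp\times\Hp$. Both of its projections are proper, and it contains a piece of the graph of $\psi_j$. Let $\Gamma_j$ be the irreducible component containing that piece. It is a proper correspondence.

The set $\Gamma_1\times\dots\times\Gamma_m\times\{(p,p):p\in D_0\}$ is irreducible of dimension $n$. So is $\Gamma$, and their intersection has dimension $n$. Therefore they are equal. \qed

\medskip

If $\Gamma$ is the graph of a map, then each $\Gamma_j$ is the graph of a proper self-map of $\Hp$. After a Cayley transform such a map is a finite Blaschke product. So conclusion (ii) of Theorem~\ref{thm-main} holds for proper maps between equidimensional Siegel domains.

\begin{proof}[Proof of Corollary~\ref{cor-factor}]
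By \cite{VGP} we may assume that $D$ is a Siegel domain, and then $m=0$. The map $f$ is finite. The set $\{(p,q)\in D\times D:f(p)=f(q)\}$ is locally defined by $n$ equations, and its projections are finite and proper. So each of its irreducible components is a proper correspondence. By Theorem~\ref{thm-siegel}, each component is the graph of some $\gamma\in\Aut(D)$, and $f\circ\gamma=f$. The automorphisms with this property form a group, which is finite because $f$ has finite degree. Its orbits are the fibres of $f$.
\end{proof}

\section{Proof of Theorem~\ref{thm-main}}\label{sec-proof1}

Both domains in Theorem~\ref{thm-main} have automorphism groups that act cocompactly. For a bounded domain with this property, the Kobayashi distance $d$ has relatively compact balls and the domain is taut \cite[Section~3]{Zi}. The Bergman metric is complete and has bounded curvature, so its Brownian motion is defined for all time.

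\subsection{Rescaling along a Brownian path}
Let $x_t$ be the Brownian motion of the Bergman metric of $D'$. We use it as a substitute for radial approach to the boundary, which plays a similar role for symmetric domains in the work of Mok and Tsai \cite{MT}.

\begin{lem}\label{lem-fatou}
Let $h$ be a bounded holomorphic function on $D'$. Almost surely, $h(x_t)$ has a limit $h_\infty$, and for every $R>0$
\[ \sup\{\abs{h(x)-h_\infty}:d(x,x_t)\leq R\}\to0\qquad\text{as }t\to\infty.\]
If $h\not\equiv0$, then $h_\infty\neq0$ almost surely.
\end{lem}
\begin{proof}
The metric is K\"ahler, so $h$ is harmonic, and $h(x_t)$ is a bounded martingale. It therefore converges. The function $H(x)=\Ex_x\abs{h_\infty}^2$ is bounded and harmonic, and $H(x_t)\to\abs{h_\infty}^2$ almost surely. For $c\in\cx$, the harmonic function
\[ \Ex_x\abs{h_\infty-c}^2=H(x)-2\Re(\ol ch(x))+\abs c^2\]
dominates $\abs{h(x)-c}^2$. By cocompactness, Harnack's inequality holds on balls of radius $R$ with a constant $C_R$ independent of the centre. Taking $c=h(x_t)$, we get for $d(x,x_t)\leq R$
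\[ \abs{h(x)-h(x_t)}^2\leq C_R\bigl(H(x_t)-\abs{h(x_t)}^2\bigr)\to0.\]

If $h\not\equiv0$, then $h(x_1)\neq0$ almost surely, because $x_1$ has a density. The function $\log\abs h$ is subharmonic and bounded above. So $\Ex(\log\abs{h_\infty}\mid x_1)\geq\log\abs{h(x_1)}>-\infty$.
\end{proof}

\begin{prop}\label{prop-rescale}
Let $f:D\to D'$ be a proper holomorphic map between bounded domains in $\cx^n$ whose automorphism groups act cocompactly. For almost every path $x_t$, there is a holomorphic branch $G$ of $f^{-1}$, defined on an open subset of $D'$, with the following property. For each $R$, it is defined on the ball of radius $R$ about $x_t$ for all large $t$, and
\[ \inf_g\ \sup\{d(G(x),g(x)):d(x,x_t)\leq R\}\to0\qquad\text{as }t\to\infty,\]
where $g$ ranges over the biholomorphisms $D'\to D$. In particular $D$ and $D'$ are biholomorphic.
\end{prop}
\begin{proof}
Let $r$ be the degree of $f$. The symmetric polynomials in the $r$ points of $f^{-1}(x)$ are bounded holomorphic functions of $x\in D'$. Among them is the discriminant of the values of a generic linear functional on these points, which is not identically zero. By Lemma~\ref{lem-fatou}, almost surely the fibres converge to $r$ distinct points $p_1,\dots,p_r\in\ol D$, uniformly on balls of fixed radius about $x_t$.

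Choose disjoint Euclidean balls about the $p_i$. Consider the open set of $x\in D'$ whose fibre has one point in each ball, and let $G(x)$ be the point near $p_1$. Then $G$ is holomorphic, and its domain contains the ball of radius $R$ about $x_t$ for all large $t$.

Let $t_k\to\infty$. Choose $\gamma_k'\in\Aut(D')$ and $\gamma_k\in\Aut(D)$ such that the points $(\gamma_k')^{-1}(x_{t_k})$ and $\gamma_k^{-1}(G(x_{t_k}))$ stay in compact sets. By tautness, after passing to a subsequence,
\[ \gamma_k^{-1}\circ G\circ\gamma_k'\to g,\qquad(\gamma_k')^{-1}\circ f\circ\gamma_k\to f_\infty\]
locally uniformly, for holomorphic maps $g:D'\to D$ and $f_\infty:D\to D'$. We have $f_\infty\circ g=\id$. So $g(D')$ is open, and $g\circ f_\infty$ is the identity on $g(D')$, hence on $D$. Thus $g$ is biholomorphic. The maps $\gamma_k\circ g\circ(\gamma_k')^{-1}$ give the required approximation along the subsequence. Since the sequence $t_k$ was arbitrary, the proposition follows.
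\end{proof}

This proves conclusion (i). If one of $D$ and $D'$ is homogeneous, then both are, and conclusion (ii) follows from \cite{VGP} and Section~\ref{sec-proof2}. It remains to treat a proper self-map $f$ of a simply connected bounded domain $D$ that covers a compact manifold.

\subsection{The rigid factor}
A compact quotient of $D$ has ample canonical bundle, so the following theorem applies. It is used for a related purpose in \cite{Zi}.

\begin{result}[Frankel \cite{Fr}, Nadel \cite{Na}]\label{res-FN}
The universal cover of a compact complex manifold with ample canonical bundle is biholomorphic to a product $S\times Y$, where $S$ is a bounded symmetric domain and $\Aut(Y)$ is discrete. Either factor may be a point.
\end{result}

Write $D=S\times Y$, and let $\pi:D\to Y$ be the projection. A slice $\{s\}\times Y$ gives a bounded holomorphic embedding $\iota=(\iota_1,\dots,\iota_n):Y\to\cx^n$. The identity component of the automorphism group of a product of hyperbolic manifolds is the product of the identity components of the factors \cite{Ko}. So the fibres of $\pi$ are the orbits of the identity component of $\Aut(D)$. Every automorphism of $D$ therefore induces an automorphism of $Y$. In particular the countable group $\Aut(Y)$ acts cocompactly on $Y$.

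\begin{lem}\label{lem-rigid}
There is $\beta\in\Aut(Y)$ with $\beta\circ\pi\circ f=\pi$.
\end{lem}
\begin{proof}
First, there is $\epsilon>0$ such that two distinct automorphisms of $Y$ are never uniformly $\epsilon$-close on a Kobayashi ball of radius $1$. Otherwise, conjugating and using cocompactness, we would find automorphisms different from the identity that converge to the identity on a fixed ball. By Vitali's theorem they would converge to it on all of $Y$, contradicting discreteness.

For $\beta\in\Aut(Y)$ and $1\leq a\leq n$, define a bounded holomorphic function on $D$ by
\[ h_{\beta,a}(x)=\prod_{p\in f^{-1}(x)}\bigl(\iota_a(\pi p)-\iota_a(\beta\pi x)\bigr),\]
where the points are counted with multiplicity. There are countably many such functions. So we can fix a continuous path $x_t$ that satisfies Proposition~\ref{prop-rescale}, and along which every $h_{\beta,a}\not\equiv0$ has a nonzero limit.

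By that proposition, there are $\beta_t\in\Aut(Y)$, defined for large $t$, such that
\[ \sup\{d_Y(\pi G(x),\beta_t\pi x):d(x,x_t)\leq2\}\to0.\]
Let $t,t'$ be large, with $d(x_t,x_{t'})\leq1$. The unit ball about $x_t$ projects onto the unit ball about $\pi x_t$, so $\beta_t$ and $\beta_{t'}$ are $\epsilon$-close on the latter. Hence they are equal. As the path is continuous, $\beta_t$ equals a fixed $\beta$ for all large $t$.

Bounded holomorphic functions are Lipschitz for the Kobayashi distance. So the factor of $h_{\beta,a}(x_t)$ with $p=G(x_t)$ tends to zero, while the other factors are bounded. By the choice of the path, $h_{\beta,a}\equiv0$ for every $a$. This means that $f$ maps the zero set of the holomorphic function
\[ p\mapsto\iota_a(\pi p)-\iota_a(\beta\pi f(p))\]
onto $D$. That zero set therefore has dimension $n$, and the function vanishes identically. Since $\iota$ is injective, the lemma follows.
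\end{proof}

\subsection{End of the proof}
By Lemma~\ref{lem-rigid}, $f(s,u)=(f_u(s),\beta^{-1}u)$ for $s\in S$ and $u\in Y$. Each $f_u:S\to S$ is proper. Realize $S$ as the product of the Harish-Chandra realizations of its irreducible factors. By the homogeneous case, already proved, $f_u$ is a composition of automorphisms of $S$ with a product of finite Blaschke products on the disc factors. Hence $f_u$ extends continuously to $\ol S$ and maps the Shilov boundary into itself.

The Shilov boundary lies in a Euclidean sphere about $0$. For a point $b$ of it, the map
\[ u\mapsto f_u(b)=\lim_{\tau\uparrow1}f_u(\tau b)\]
is holomorphic by Vitali's theorem, and it has constant norm. It is therefore constant. Since $f_u$ is determined by its values on the Shilov boundary, it does not depend on $u$.

Thus $f=f_S\times\beta^{-1}$ for a single proper self-map $f_S$ of $S$. Applying the homogeneous case to $f_S$ gives conclusion (ii), and Theorem~\ref{thm-main} is proved. \qed

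\end{document}
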